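\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\Rej}{\mathrm{Rej}}
\newcommand{\rej}{\mathsf{rej}}

\title{Undecidability of the inhomogeneous P\'olya problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Theorems of Poincar\'e and P\'olya, together with their extensions to modules, decide whether a homogeneous linear system can be solved by nonzero polynomials with nonnegative real coefficients. We prove that the inhomogeneous problem is undecidable, already for one equation with two unknown polynomials in one variable. It becomes decidable when P\'olya's denominators are allowed. We also deduce undecidability of reachability for linear systems with convex constraints, and of termination of linear constraint loops from given initial states.
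\end{abstract}

\maketitle

\section{Introduction}

One of the oldest ways to show that a polynomial is positive is to multiply it until no negative coefficient is left. Poincar\'e \cite{Poincare} proved that this can be done for every $a\in\RR[t]$ that is positive on $(0,\infty)$, and P\'olya \cite{Polya} showed that a power of $1+t$ serves as a multiplier. Write $\RR_{\ge0}[t]$ for the semiring of polynomials with nonnegative real coefficients. These results say that the linear equation $af=g$ has a solution in nonzero $f,g\in\RR_{\ge0}[t]$ exactly when $a>0$ on $(0,\infty)$. Explicit degree bounds for a solution are known \cite{PowersReznick}.

A similar picture holds for all \emph{homogeneous} linear systems. Einsiedler, Mouat and Tuncel \cite{EMT} characterized their solvability by evaluations and initial forms, and obtained a decision procedure. Local-global principles of this kind underlie Dong's algorithms for equations over polynomial semirings and for semigroups in metabelian groups \cite{Dong1,Dong2}.

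For \emph{inhomogeneous} systems, the closest earlier result is due to Narendran \cite{Narendran}: solvability over $\NN[t]$ is undecidable. Integrality is a strong tool in that setting. For instance, the condition $f(1)=1$ forces $f\in\NN[t]$ to be a monomial. Over $\RR_{\ge0}[t]$ or $\QQ_{\ge0}[t]$ the solution set is convex, and the problem is a linear program whose constraints repeat periodically. To our knowledge, its decidability was open. Our main result settles it in the negative.

\begin{theoremintro}[see Theorem~\ref{thm:single}]\label{thm:A}
There is a polynomial $a\in\ZZ[t]$ such that no algorithm decides, given $b\in\ZZ[t]$, whether
\[
af+b=g
\]
has a solution $f,g\in\RR_{\ge0}[t]$. The same holds for solutions in any set $\mathcal S$ with $\QQ_{\ge0}[t]\subseteq\mathcal S\subseteq\RR_{\ge0}(\!(t)\!)$.
\end{theoremintro}

The second statement covers Laurent polynomials and power series, with real or rational coefficients. The number of unknowns is optimal, since an equation in one unknown polynomial is solved by division. Theorem~\ref{thm:A} also rules out a computable bound on the degree of a smallest solution, because the problem in a fixed degree is a finite linear program.

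The proof starts from a simulation of counter machines by a recurrence that involves maxima, in the tradition of \cite{KCG,SiegelmannSontag}. Linear inequalities can bound a variable from below by a maximum, but in general they cannot force equality. We therefore describe the run as the optimal solution of a linear program. This idea goes back to Mangasarian's work on complementarity problems \cite{Mangasarian}; see also \cite{BKNPS} for related simulations by value iteration. The point is that the dual program is periodic too. Hence the primal constraints, the dual constraints and the vanishing of the duality gap form one periodic system, which pins down the run. A separate construction packs this system into a single equation.

The second theorem shows that undecidability comes from the absence of denominators.

\begin{theoremintro}[see Theorem~\ref{thm:decidable}]\label{thm:B}
Given $A\in\QQ[t]^{m\times n}$ and $B\in\QQ[t]^m$, one can decide whether there are $N\in\NN$ and $F\in\RR_{\ge0}[t]^n$ with $AF=(1+t)^NB$.
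\end{theoremintro}

This is an affine variant of the local-global principles in \cite{EMT,Dong1}, and it is proved by a gluing argument of the same kind.

\medskip
\paragraph{\textbf{Applications to loops and control.}}
A \emph{linear constraint loop} is a program without branching in which consecutive states are related by a fixed system of linear inequalities. Whether termination of such loops from a given set of initial states is decidable has been an open problem in program verification, see \cite{BGM,BGOW}. Over the integers, Ben-Amram, Genaim and Masud \cite{BGM} proved EXPSPACE-hardness, and undecidability when an irrational coefficient is allowed. We prove undecidability with rational coefficients, for a fixed loop, over each of $\ZZ$, $\QQ$ and $\RR$ (Theorem~\ref{thm:loops}). Termination from \emph{all} states is a different problem, which we do not treat.

For linear control systems, reachability is known to be undecidable when the set of inputs is a finite union of affine subspaces \cite{FOPSW}. We obtain undecidability with convex data: one nonnegative input, and a state confined to one half-space (Corollary~\ref{cor:control}). Our argument needs the state constraint, so it does not answer the question of \cite{FOPSW} about convex input constraints alone.

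\medskip
\paragraph{\textbf{Organization.}}
Section~\ref{sec:recurrences} translates counter machines into piecewise linear recurrences. Section~\ref{sec:systems} turns these into linear systems by duality, and Section~\ref{sec:single} completes the proof of Theorem~\ref{thm:A}. Theorem~\ref{thm:B} is proved in Section~\ref{sec:denominators}, and Section~\ref{sec:applications} contains the applications.

\medskip
\paragraph{\textbf{Notation.}}
The set $\NN$ contains $0$, and $\RR_{\ge0}(\!(t)\!)$ is the set of formal Laurent series with nonnegative coefficients. If $x$ is a series or a vector of series, then $x_s$ is its coefficient of $t^s$, and $x\succeq0$ means that all coefficients are nonnegative. Inequalities between vectors are read entrywise. For $v\in\RR^d$ we put $|v|=\sum_i|v_i|$, and $v^+$ is the entrywise maximum of $v$ and $0$. The all-ones vector is $\one$.

\section{Piecewise linear recurrences}\label{sec:recurrences}

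\subsection{Orbits}
The following recurrences serve as our model of computation.

\begin{definition}
Let $M\in\ZZ^{d\times d}$ and $b\in\ZZ[t]^d$. The \emph{orbit} of $b$ under $M$ is the vector of power series $x=\sum_{s\ge0}x_st^s$ defined by
\begin{equation}\label{eq:orbit}
x_{-1}=0,\qquad x_s=(Mx_{s-1}+b_s)^+\quad\text{for } s\ge0.
\end{equation}
\end{definition}

With $w_s\coloneqq x_s-Mx_{s-1}-b_s$, the recurrence \eqref{eq:orbit} is equivalent to
\begin{equation}\label{eq:complementarity}
x_s\ge0,\qquad w_s\ge0,\qquad x_s\cdot w_s=0\qquad\text{for all } s\ge0 .
\end{equation}
Only the last of these conditions is nonlinear.

\begin{example}\label{ex:running}
Let $M=\left(\begin{smallmatrix}1&-1\\1&0\end{smallmatrix}\right)$, and let $b$ be the constant vector $(2,1)$. The orbit is a vector of polynomials, with coefficients $x_0=(2,1)$, $x_1=(1,2)$ and $x_2=(0,1)$. The linear conditions in \eqref{eq:complementarity} do not determine it, as they also hold for $2x$.
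\end{example}

\subsection{Counter machines}
A \emph{counter machine} has finitely many counters $c_1,c_2,\dots$ with values in $\NN$, and finitely many states. Among these are an initial state $\mathsf{in}$ and two halting states $\mathsf{acc}$ and $\rej$. Every non-halting state $\sigma$ acts on one counter $c_{j(\sigma)}$, in one of two ways.
\begin{itemize}
\item An \emph{increment state} adds $1$ to the counter and passes to a state $\sigma^{\uparrow}$.
\item A \emph{test state} passes to a state $\sigma^{0}$ if the counter is zero. Otherwise it subtracts $1$ and passes to a state $\sigma^{\downarrow}$.
\end{itemize}
On input $\nu\in\NN$, the machine starts in state $\mathsf{in}$ with $c_1=\nu$ and all other counters zero. Let $\Acc$ and $\Rej$ be the sets of inputs on which it reaches $\mathsf{acc}$ and $\rej$, respectively.

Counter machines compute all partial recursive functions \cite{Minsky}. There is also a partial recursive function with values in $\{0,1\}$ that has no total recursive extension \cite{Rogers}. We can therefore fix a machine that empties all its counters before halting, and for which
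\begin{equation}\label{eq:inseparable}
\text{no decidable subset of $\NN$ contains $\Acc$ and is disjoint from $\Rej$.}
\end{equation}

\begin{lemma}\label{lem:machine}
There are a nonzero matrix $M\in\ZZ^{d\times d}$, a coordinate function $\rho\colon\RR^d\to\RR$, and computable sequences $\xi_\nu\in\NN^d$ and $\eta_\nu\in\NN[t]^d$ with the following properties. The vector $\eta_\nu$ has degree $\nu$, and its coefficients of $1,t,\dots,t^\nu$ are standard basis vectors. If $x$ is the orbit of either $\xi_\nu$ or $\eta_\nu$, then:
\begin{enumerate}
\item[(i)] for $\nu\in\Acc$, the orbit is a vector of polynomials and $\rho(x_s)=0$ for all $s$;
\item[(ii)] for $\nu\in\Rej$, we have $\rho(x_s)=1$ for some $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a coordinate $c_j$ for each counter, $u_\sigma$ for each state, $v_\sigma$ for each non-halting state, and $y_\sigma$ for each test state. Let $M$ be the matrix of the linear map
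\begin{align*}
v'_\sigma&=u_\sigma, \qquad\qquad y'_\sigma=u_\sigma-c_{j(\sigma)},\\
u'_\tau&=\sum_{\sigma^\uparrow=\tau}v_\sigma+\sum_{\sigma^0=\tau}y_\sigma+\sum_{\sigma^\downarrow=\tau}(v_\sigma-y_\sigma),\\
c'_j&=c_j+\sum_{\substack{\sigma\text{ increment}\\ j(\sigma)=j}}v_\sigma-\sum_{\substack{\sigma\text{ test}\\ j(\sigma)=j}}(v_\sigma-y_\sigma).
\end{align*}
Encode a configuration in state $\sigma$ by the vector with $u_\sigma=1$, with the counter values as the coordinates $c_j$, and with zeros elsewhere.

Suppose that $\sigma$ is not halting, and apply $x\mapsto(Mx)^+$. The counters do not change, and $v_\sigma$ becomes $1$. If $\sigma$ is a test state whose counter is zero, then $y_\sigma$ also becomes $1$. All other coordinates become $0$. A second application therefore gives the encoding of the next configuration. A halting configuration with empty counters is sent to $0$.

Let $\rho$ be the coordinate $u_{\rej}$, and let $e_c$ and $e_{\mathsf{in}}$ be the basis vectors of the coordinates $c_1$ and $u_{\mathsf{in}}$. Put
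\[
\xi_\nu=\nu e_c+e_{\mathsf{in}},\qquad \eta_\nu=\sum_{s<\nu}t^se_c+t^\nu e_{\mathsf{in}}.
\]
The vector $\xi_\nu$ encodes the initial configuration, so its orbit satisfies (i) and (ii). The orbit of $\eta_\nu$ has $x_s=(s+1)e_c$ for $s<\nu$ and $x_\nu=\xi_\nu$, and from then on it follows the orbit of $\xi_\nu$.
\end{proof}

\section{Undecidability for systems}\label{sec:systems}

In this section we replace the nonlinear condition in \eqref{eq:complementarity} by linear conditions on additional unknowns.

\subsection{Orbits via duality}
For a nonzero matrix $M\in\ZZ^{d\times d}$, set $L=4\max_j\sum_i|M_{ij}|\ge4$ and $\gamma=1/L$. For all $v\in\RR^d$ we then have
\begin{equation}\label{eq:norm}
|\gamma Mv|\le\tfrac14|v|,\qquad \|\gamma M^\top v\|_\infty\le\tfrac14\|v\|_\infty .
\end{equation}

\begin{lemma}\label{lem:duality}
Let $b\in\ZZ[t]^d$. For $x,q\in\RR_{\ge0}[\![t]\!]^d$ consider the conditions
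\begin{enumerate}
\item[(P)] $x_s\ge Mx_{s-1}+b_s$ for all $s\ge0$;
\item[(D)] $q_s\le2\cdot\one$ and $q_s\le\one+\gamma M^\top q_{s+1}$ for all $s\ge0$;
\item[(G)] $\sum_{s}\gamma^s|x_s|\le\sum_s\gamma^s\,q_s\cdot b_s$.
\end{enumerate}
If they hold, then $x$ is the orbit of $b$. Conversely, if the orbit $x$ has finite degree $T$, then there is $q\in\QQ_{\ge0}[t]^d$ of degree at most $T$ such that they hold, with equality in \textup{(G)}.
\end{lemma}

\begin{proof}
Put $w_s=x_s-Mx_{s-1}-b_s$ and $p_s=\one+\gamma M^\top q_{s+1}-q_s$. Then
\[
p_s\cdot x_s+q_s\cdot w_s=|x_s|-q_s\cdot b_s+\gamma\,q_{s+1}\cdot Mx_s-q_s\cdot Mx_{s-1}.
\]
Multiplying by $\gamma^s$ and summing, we get for every $S\ge0$
\begin{equation}\label{eq:gap}
\sum_{s\le S}\gamma^s(p_s\cdot x_s+q_s\cdot w_s)=\sum_{s\le S}\gamma^s\big(|x_s|-q_s\cdot b_s\big)+\gamma^{S+1}q_{S+1}\cdot Mx_S .
\end{equation}

Assume (P), (D) and (G). The right-hand side of (G) is a finite sum, so $\gamma^S|x_S|\to0$. As the vectors $q_s$ are bounded, the last term of \eqref{eq:gap} tends to $0$. By (G), the right-hand side of \eqref{eq:gap} has a nonpositive limit. The vectors $p_s,x_s,q_s,w_s$ are all nonnegative, so $p_s\cdot x_s=q_s\cdot w_s=0$ for all $s$. On the other hand, \eqref{eq:norm} gives
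\[
p_s+q_s=\one+\gamma M^\top q_{s+1}\ge\tfrac12\one .
\]
In each coordinate, one of $p_s$ and $q_s$ is thus positive, and so one of $x_s$ and $w_s$ is zero. This proves \eqref{eq:complementarity}.

For the converse, set $q_s=0$ for $s>T$. For $s=T,T-1,\dots,0$ define
\[
(q_s)_i=\begin{cases}1+\gamma(M^\top q_{s+1})_i&\text{if }(x_s)_i>0,\\ 0&\text{if }(x_s)_i=0.\end{cases}
\]
By \eqref{eq:norm} and descending induction, the entries of $\one+\gamma M^\top q_{s+1}$ lie in $[\frac12,\frac32]$. Hence $q\succeq0$ and (D) holds. By construction $p_s\cdot x_s=0$, and by \eqref{eq:complementarity} also $q_s\cdot w_s=0$. Now \eqref{eq:gap} for large $S$ gives equality in (G).
\end{proof}

\begin{example}
In Example~\ref{ex:running} we have $\gamma=\frac18$. The proof gives $q_2=(0,1)$, $q_1=(\frac98,1)$ and $q_0=(\frac{81}{64},\frac{55}{64})$. Both sides of (G) equal $\frac{217}{64}$.
\end{example}

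\subsection{A fixed linear system}
Condition (G) is not yet periodic, and its coefficients depend on $b$. Both problems can be removed when the coefficients of $b$ are zeros and ones.

\begin{proposition}\label{prop:system}
There are a matrix $A\in\QQ[t]^{m\times n}$ and a computable sequence $B^{(\nu)}\in\QQ[t]^m$ such that:
\begin{enumerate}
\item[(i)] for $\nu\in\Acc$, the system $AF+B^{(\nu)}\succeq0$ has a solution $F\in\QQ_{\ge0}[t]^n$ in which every coefficient of $t^s$ is at most $2^{-s}$;
\item[(ii)] for $\nu\in\Rej$, it has no solution $F\in\RR_{\ge0}[\![t]\!]^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $M$, $\rho$ and $b=\eta_\nu$ from Lemma~\ref{lem:machine}, and put $\beta=2\sum_{s<\nu}L^st^s$. The unknowns are three vectors $x,q,r$ of length $d$ and two scalars $e,z$, all with nonnegative coefficients. We impose
\begin{align}
x-tMx-b&\succeq0, & -\rho(x)&\succeq0,\label{eq:L1}\\
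1-(1-t)e&\succeq0, & 2e\one-q&\succeq0,\label{eq:L2}\\
t(e\one-q)+\gamma M^\top q+\one&\succeq0,\label{eq:L3}\\
q-r&\succeq0, & 2b-r&\succeq0,\label{eq:L4}\\
\one\cdot(r-x)+(1-Lt)(\beta-z)&\succeq0.\label{eq:L5}
\end{align}
Only the inhomogeneous terms depend on $\nu$.

Consider a solution in power series. Condition (P) is part of \eqref{eq:L1}. By \eqref{eq:L2} we have $1\ge e_0\ge e_1\ge\cdots$ and $q_s\le2\cdot\one$. The coefficient of $t^{s+1}$ in \eqref{eq:L3} then gives (D). The entries of $b_s$ are $0$ or $1$, so \eqref{eq:L4} implies $|r_s|\le q_s\cdot b_s$. Multiply the coefficient of $t^s$ in \eqref{eq:L5} by $\gamma^s$, and sum over $s\le S$. For $S\ge\nu$ this gives
\[
\sum_{s\le S}\gamma^s\big(|r_s|-|x_s|\big)\ \ge\ \gamma^S(z_S-\beta_S)=\gamma^Sz_S\ \ge\ 0 .
\]
Thus (G) holds, and $x$ is the orbit of $b$ by Lemma~\ref{lem:duality}. Since $\rho(x)=0$ by \eqref{eq:L1}, we conclude that $\nu\notin\Rej$.

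Now let $\nu\in\Acc$. Let $x$ be the orbit, which has finite degree $T\ge\nu$, and take $q$ from Lemma~\ref{lem:duality}. Put $e=1+t+\dots+t^T$, and let $r_s$ be the entrywise product of $q_s$ and $b_s$. Then \eqref{eq:L1}--\eqref{eq:L4} hold, where the constant term of \eqref{eq:L3} is nonnegative by \eqref{eq:norm}. Equality in (G) reads
\[
X\coloneqq\sum_s\gamma^s|x_s|=\sum_s\gamma^s|r_s| .
\]
From $|x_s|\le|Mx_{s-1}|+1$ and \eqref{eq:norm} we get $X\le\frac14X+\frac43$, so $X<2$. Define
\[
z_S=\beta_S+L^S\sum_{s\le S}\gamma^s\big(|r_s|-|x_s|\big).
\]
The sum lies in $[-2,2]$. It is nonnegative for $S\ge\nu$, because $\deg r\le\nu$, and it vanishes for $S\ge T$. Hence $z\in\QQ_{\ge0}[t]$, and \eqref{eq:L5} holds with equality.

In this solution, every coefficient of $t^s$ is at most $4L^s$. To finish, substitute $t/(2L)$ for $t$ and divide all unknowns and inhomogeneous terms by $4$. This preserves the signs of all coefficients and gives the bound in (i).
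\end{proof}

\section{Reduction to a single equation}\label{sec:single}

We now store the unknowns and the rows of a system in different residue classes of exponents. A single multiplication treats all classes alike, so it creates unwanted unknowns and unwanted inequalities. We force the former to vanish, and we use the decay in Proposition~\ref{prop:system}(i) to satisfy the latter.

\subsection{Residue classes}
Let $m,n\ge2$ and $P=4mn$. Put $v_j=2nj+n-1$ for $0\le j<m$, and
\[
U=\{0,\dots,n-1\},\qquad V=\{v_0,\dots,v_{m-1}\},\qquad \Delta=\{\,2nj+l\mid 0\le j<m,\ 0\le l<n\,\}.
\]
These are subsets of $\{0,\dots,P-1\}$. Every element of $\Delta$ is uniquely of the form $v_j-i$ with $i\in U$. For $k\in\ZZ$, we write $[k]\in\{0,\dots,P-1\}$ for its residue modulo $P$.

\begin{lemma}\label{lem:classes}
Let $k\in\ZZ$.
\begin{enumerate}
\item[(i)] If $[k]\notin V$, then $[k-i]\notin\Delta$ for some $i\in\{0,n-1\}$.
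\item[(ii)] If $[k]\notin U$, then $[v_j-k]\notin\Delta$ for some $j\in\{0,m-1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $[k]=2nj+l\in\Delta$. Since $[k]\notin V$, we have $l<n-1$. The residue of $k-(n-1)$ modulo $2n$ is then $l+n+1\ge n$, so $[k-(n-1)]\notin\Delta$.

(ii) Suppose $[v_0-k]=2nj+l\in\Delta$. If $j=0$, then $[k]=n-1-l\in U$. So $1\le j\le m-1$, and $[v_{m-1}-k]=2n(j+m-1)+l$ lies in $[2mn,4mn)$, outside $\Delta$.
\end{proof}

\subsection{The equation}
Theorem~\ref{thm:A} follows at once from \eqref{eq:inseparable} and the next statement.

\begin{theorem}\label{thm:single}
There are $a\in\ZZ[t]$ with $a(0)=0$ and a computable sequence $b^{(\nu)}\in\ZZ[t]$ such that:
\begin{enumerate}
\item[(i)] for $\nu\in\Acc$, the inequality $af+b^{(\nu)}\succeq0$ has a solution $f\in\QQ_{\ge0}[t]$;
\item[(ii)] for $\nu\in\Rej$, it has no solution $f\in\RR_{\ge0}(\!(t)\!)$.
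\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to construct $a$ and $b=b^{(\nu)}$ over $\QQ$, since multiplying either by a positive integer only rescales the solutions.

Take $A$ and $B=B^{(\nu)}$ from Proposition~\ref{prop:system}. Add to $A$ a first and a last column of zeros. Add to both $A$ and $B$ a first and a last row of zeros. The proposition remains true, and we keep the notation $m\times n$ for the new size. In this proof, $A_{ji}$, $B_j$ and $F_i$ denote entries, indexed by $0\le j<m$ and $0\le i<n$. Put
\[
\theta=\sum_{0\le\delta<P,\ \delta\notin\Delta}t^\delta,\qquad
\tilde a=-\theta+\sum_{j,i}t^{P+v_j-i}A_{ji}(t^P).
\]
Let $C\ge1$ be the sum of the absolute values of the coefficients of $\tilde a$. Choose integers $D\ge E\ge1$ with $\deg\tilde a<EP$ and $2^{D-E}\ge C$, and define
\[
a=\tilde a+t^{DP}\theta,\qquad
b=\sum_jt^{P+v_j}B_j(t^P)+C\sum_{\substack{0\le k<(D+1)P\\ [k]\notin V}}t^k .
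\]
We have $a\equiv-\theta\pmod{t^P}$. In particular, the lowest term of $a$ is $-t^n$.

For a vector $F$ of series, write $f_F=\sum_it^iF_i(t^P)$. The part of $a$ with exponents congruent to $v_j-i$ modulo $P$ is $t^{P+v_j-i}A_{ji}(t^P)$. Hence the part of $af_F+b$ with exponents congruent to $v_j$ is
\begin{equation}\label{eq:rows}
t^{P+v_j}\,(AF+B)_j(t^P).
\end{equation}
It is zero for $j=0$ and for $j=m-1$.

We first prove (ii). Suppose that $f\in\RR_{\ge0}(\!(t)\!)$ satisfies $af+b\succeq0$. If $f\neq0$, the lowest term of $af$ is negative, and it must be compensated by a term of the polynomial $b$. So all exponents of $f$ are at least $-n$. The residues of $-n,\dots,-1$ are not in $U$. We can thus write $f=f_F+h$, where $F\in\RR_{\ge0}[\![t]\!]^n$ and $h\succeq0$ has no exponent with residue in $U$.

Assume that $h\ne0$, and let $k$ be its lowest exponent. By Lemma~\ref{lem:classes}(ii), there is $j\in\{0,m-1\}$ with $\delta\coloneqq[v_j-k]\notin\Delta$. By \eqref{eq:rows}, the coefficient of $t^{k+\delta}$ in $af_F+b$ is zero. Its coefficient in $ah$ is
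\[
\sum_{l=0}^{\delta}a_l\,h_{k+\delta-l}\ \le\ -h_k\ <\ 0,
\]
because $a_l\le0$ for $l<P$ and $a_\delta=-1$. This is a contradiction, so $h=0$. Now \eqref{eq:rows} shows that $AF+B\succeq0$, and therefore $\nu\notin\Rej$.

To prove (i), let $F$ be the solution from Proposition~\ref{prop:system}(i), and let $T$ bound its degree. The first and last columns of $A$ vanish, so we may take
\[
F_0=F_{n-1}=\sum_{s=0}^T2^{-s}t^s .
\]
We claim that $f=f_F$ works. Fix an exponent $k\ge0$. If $[k]\in V$, the coefficient of $t^k$ in $af+b$ is nonnegative by \eqref{eq:rows}.

Let $[k]\notin V$, and put $s=\lfloor k/P\rfloor$. The coefficients of $t^k$ in $b$ and in $t^{DP}\theta f$ are nonnegative. Let $c$ be the coefficient of $t^k$ in $\tilde af$. It involves only terms of $f$ with exponent greater than $(s-E)P$. Hence
\[
|c|\le C\min\{1,2^{E-s}\},\qquad\text{and}\qquad c=0\ \text{ if } s>T+E .
\]
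If $s\le D$, then $c$ is compensated by $b_k=C$. It remains to treat the range $D<s\le T+E$. By Lemma~\ref{lem:classes}(i), there is $i\in\{0,n-1\}$ with $\delta\coloneqq[k-i]\notin\Delta$. Write $k=i+\delta+s'P$, where $s'\in\{s-1,s\}$. Then $0\le s'-D\le T$, so $f$ contains the term $2^{D-s'}t^{\,i+(s'-D)P}$. The coefficient of $t^k$ in $t^{DP}\theta f$ is therefore at least
\[
2^{D-s'}\ \ge\ 2^{D-s}\ \ge\ C\,2^{E-s}\ \ge\ |c| . \qedhere
\]
\end{proof}

Positivity certificates in the style of Krivine \cite{Krivine} write a polynomial as a nonnegative combination of products of given generators. Their existence is undecidable already for three fixed generators.

\begin{corollary}
Let $a$ be as in Theorem~\ref{thm:single}. Membership of integer polynomials in the semiring $\RR_{\ge0}[\,t,\ y,\ -ya(t)\,]\subseteq\RR[t,y]$ is undecidable.
\end{corollary}

\begin{proof}
The semiring is graded by the degree in $y$. Its elements of degree one are the polynomials $y(g-af)$ with $f,g\in\RR_{\ge0}[t]$. So it contains $yb(t)$ exactly when $af+b=g$ is solvable.
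\end{proof}

\section{Decidability with P\'olya denominators}\label{sec:denominators}

We use P\'olya's theorem \cite{Polya} in the following form: if $h\in\RR[t]$ is positive on $(0,\infty)$, then $(1+t)^Nh\succeq0$ for all large $N$. This turns conditions on coefficients into conditions on values, and the latter can be checked pointwise. Let $\Lambda=\RR[t,(1+t)^{-1}]$.

\begin{proposition}\label{prop:localglobal}
For $F^0\in\Lambda^n$ and $W\in\Lambda^{n\times k}$, the following are equivalent.
\begin{enumerate}
\item[(i)] There is $G\in\Lambda^k$ such that $F^0+WG>0$ on $(0,\infty)$.
\item[(ii)] There is $K>0$ such that for every $\tau>0$ some $g\in\RR^k$ satisfies $F^0(\tau)+W(\tau)g>0$, with $\|g\|_\infty\le K$ if $\tau\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Elements of $\Lambda$ are bounded on $[0,1]$, so (i) implies (ii). Assume (ii), and pass to the coordinate $u=t/(1+t)$. Then $\Lambda=\RR[u,(1-u)^{-1}]$, and the half-line becomes the interval $(0,1)$.

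Order $\RR(u)$ by signs at $0^+$. By Fourier--Motzkin elimination, a finite system of strict and weak linear inequalities is solvable over this field if it is solvable at all small $u>0$. So there is $G^0\in\RR(u)^k$, without a pole at $0$, such that $F^0+WG^0>0$ near $0^+$. The same argument gives $G^1\in\RR(u)^k$ with $F^0+WG^1>0$ near $1^-$.

At each point the solutions form a convex set, and a solution at one point remains a solution nearby. A partition of unity thus yields a continuous map $\tilde G\colon(0,1)\to\RR^k$ with $F^0+W\tilde G>0$, equal to $G^0$ near $0$ and to $G^1$ near $1$. Put $\omega=u(1-u)$. Since $\tilde G$ is rational near both endpoints, there are $\varepsilon>0$ and $l\in\NN$ such that, on $(0,1)$,
\[
F^0+W\tilde G\ge\varepsilon\,\omega^l\,\one\qquad\text{and}\qquad\omega^lW\text{ is bounded.}
\]
Choose $j\in\NN$ such that $(1-u)^jG^1$ has no pole at $1$. Apply Hermite interpolation to $(1-u)^jG^0$ at $0$ and to $(1-u)^jG^1$ at $1$, and divide by $(1-u)^j$. This gives $H\in\Lambda^k$ such that $(\tilde G-H)/\omega^{2l}$ extends continuously to $[0,1]$. Approximate this function uniformly within $\delta$ by $Q\in\RR[u]^k$, and set $G=H+\omega^{2l}Q$. The entries of $W(G-\tilde G)$ are bounded by a fixed multiple of $\delta\omega^l$. Hence $G$ satisfies (i) for small $\delta$.
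\end{proof}

\begin{theorem}\label{thm:decidable}
There is an algorithm that, given $A\in\QQ[t]^{m\times n}$ and $B\in\QQ[t]^m$, decides whether $AF=(1+t)^NB$ for some $N\in\NN$ and $F\in\RR_{\ge0}[t]^n$.
\end{theorem}

\begin{proof}
By P\'olya's theorem, such $N$ and $F$ exist if and only if $AF=B$ has a solution in $\Lambda^n$ each of whose entries is either zero or positive on $(0,\infty)$. We try all sets of zero entries and delete the corresponding columns of $A$. So we may ask for a solution all of whose entries are positive.

The Smith normal form of $A$ over $\QQ[t]$ decides whether $AF=B$ is solvable over $\Lambda$. If so, it gives $F^0$ and $W$, defined over $\QQ$, such that the solution set is $F^0+W\Lambda^k$. Condition (ii) of Proposition~\ref{prop:localglobal} is a first-order sentence over the ordered field $\RR$ with rational coefficients. It is decidable by Tarski's theorem \cite{Tarski}.
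\end{proof}

\begin{example}
The equation $f+g=1-t+t^2$ has no solution in $\RR_{\ge0}[t]$. It acquires one after its right-hand side is multiplied by $1+t$. In contrast, $tf-g=(1+t)^N$ has no solution for any $N$, as the constant terms show. Yet $\tau f-g=1$ has positive real solutions for each $\tau>0$. So the bound $K$ in Proposition~\ref{prop:localglobal} cannot be dropped.
\end{example}

\section{Constrained control and linear loops}\label{sec:applications}

Reading the exponent of $t$ as time turns Theorem~\ref{thm:single} into a statement about control. Consider a system
\begin{equation}\label{eq:control}
\zeta_{s+1}=H\zeta_s+u_sh,\qquad u_s\ge0,\qquad \lambda\cdot\zeta_s\ge0,
\end{equation}
with states $\zeta_s\in\RR^k$ and scalar inputs $u_s$. The matrix $H$ and the vectors $h,\lambda,\zeta_0$ are rational.

\begin{corollary}\label{cor:control}
It is undecidable whether a given system \eqref{eq:control} has a trajectory from $\zeta_0$ to the origin. It is also undecidable whether it has an infinite trajectory starting at $\zeta_0$. Both statements hold for real and for rational inputs, and with $H$ nilpotent.
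\end{corollary}

\begin{proof}
Take $a$ and $b=b^{(\nu)}$ from Theorem~\ref{thm:single}. The states are the polynomials of degree at most $\max\{\deg a,\deg b\}$. We set
\[
\zeta_0=b,\qquad \zeta_{s+1}=\frac{\zeta_s-\zeta_s(0)}{t}+u_s\,\frac at,
\]
with the state constraint $\zeta_s(0)\ge0$. By induction on $s$,
\[
a\sum_{j<s}u_jt^j+b=\sum_{j<s}\zeta_j(0)\,t^j+t^s\zeta_s .
\]
Thus infinite trajectories correspond to solutions $f=\sum_ju_jt^j\succeq0$ of $af+b\succeq0$. A trajectory to the origin exists exactly when there is a polynomial solution. The claims follow from Theorem~\ref{thm:single} and \eqref{eq:inseparable}.
\end{proof}

A \emph{linear constraint loop} is given by a rational polyhedron $\mathcal P\subseteq\RR^k\times\RR^k$. For $R\in\{\ZZ,\QQ,\RR\}$, a \emph{run over $R$} is a sequence of points of $R^k$ in which each pair of consecutive points lies in $\mathcal P$. The loop \emph{terminates over $R$ from} $I\subseteq\RR^k$ if no infinite run over $R$ starts in $I$.

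\begin{theorem}\label{thm:loops}
There is a linear constraint loop with the following property. For each $R\in\{\ZZ,\QQ,\RR\}$, it is undecidable whether the loop terminates over $R$ from a given rational polyhedron $I$.
\end{theorem}

\begin{proof}
Take $M$, $\rho$ and $\xi_\nu$ from Lemma~\ref{lem:machine}. A state is a tuple $(x,q,z,\kappa)\in\RR^d\times\RR^d\times\RR\times\RR$, and primes denote the next state. Define $\mathcal P$ by
\begin{gather*}
x\ge0,\qquad \rho(x)=0,\qquad 0\le q\le2\kappa\one,\qquad z\ge0,\\
x'\ge Mx,\qquad q\le\kappa\one+\gamma M^\top q',\qquad z'=L(z-\one\cdot x),\qquad \kappa'=\kappa .
\end{gather*}
Let $I_\nu$ be the polyhedron given by $\kappa\ge1$, $x=\kappa\xi_\nu$ and $z=q\cdot\xi_\nu$.

Consider an infinite real run from $I_\nu$. The constraints of $\mathcal P$ are homogeneous, so after dividing by $\kappa$ we may assume $\kappa=1$. Conditions (P) and (D) of Lemma~\ref{lem:duality} hold for $b=\xi_\nu$. So does (G), because
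\[
0\le\gamma^Sz_S=q_0\cdot\xi_\nu-\sum_{s<S}\gamma^s|x_s|\qquad\text{for all } S .
\]
Hence $x$ is the orbit of $\xi_\nu$. Since $\rho(x_s)=0$ for all $s$, we get $\nu\notin\Rej$.

Conversely, let $\nu\in\Acc$. Take the orbit $x$ of $\xi_\nu$ and the vector $q$ from Lemma~\ref{lem:duality}. Put $\kappa=1$ and $z_S=L^S\sum_{s\ge S}\gamma^s|x_s|$. This is an infinite rational run from $I_\nu$, and it is eventually equal to $(0,0,0,1)$. Multiplying it by a common denominator gives an infinite integer run from $I_\nu$.

Over each of the three rings, the loop therefore terminates from $I_\nu$ for $\nu\in\Rej$, and does not terminate for $\nu\in\Acc$. The theorem follows from \eqref{eq:inseparable}.
\end{proof}

\end{document}
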